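\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Roman{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\EE}{\mathbb E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\nn}{\mathbf n}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Caloric and adjoint caloric measure]{The two-phase problem for caloric and adjoint caloric measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An open subset of space-time carries two harmonic measures, the caloric one and the adjoint caloric one. Disjoint open sets $\Omega^\pm\subset\R^{n+1}$ thus give rise to two different two-phase problems, as time may run in the same direction or in opposite directions in the two phases. We solve the problem with opposite directions, for arbitrary open sets and every $n\ge1$.
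\begin{enumerate}
\item The common part of the caloric measure of $\Omega^+$ and the adjoint caloric measure of $\Omega^-$ consists of two pieces. One has parabolic dimension $n$, lies on horizontal sets, and has an explicit density. The other has dimension $n+1$ and is equivalent to surface measure on pieces of regular Lip$(1,1/2)$ graphs. Nothing fractal occurs.
\item We give a necessary and sufficient geometric condition for mutual singularity, for each choice of the two time directions. The $(n+1)$-dimensional piece turns out not to depend on that choice.
\item The structure theorem holds for nonnegative, disjointly supported subsolutions of two heat equations with arbitrary nonzero real heat capacities.
\end{enumerate}
The blow-ups solve the forward--backward equation $\Delta U+\partial_t|U|=0$. The proofs use neither a two-phase monotonicity formula nor the Riesz transform.
\end{abstract}

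\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the part of the boundary on which the hitting distributions of two disjoint open subsets of space-time are mutually absolutely continuous. Heat is allowed to flow forwards in one set and backwards in the other, and no regularity is asked of either.

For harmonic measure the question has a long history. Bishop, Carleson, Garnett and Jones \cite{BCGJ} proved that the harmonic measures of the two sides of a Jordan curve are singular exactly when the tangent points have zero length. Kenig, Preiss and Toro \cite{KPT} combined tangent measures with the monotonicity formula of \cite{ACF} to show that, for two-sided NTA domains, the common part has codimension one and flat blow-ups. Its rectifiability was proved by Azzam, Mourgoglou and Tolsa \cite{AMT} under the capacity density condition, and in general in their work with Volberg \cite{AMTV}, by means of the Riesz transform.

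Free boundary problems for caloric measure were studied in flat or NTA domains by Hofmann, Lewis and Nystr\"om \cite{HLN}, Nystr\"om \cite{Ny} and Engelstein \cite{En}. Mourgoglou and Puliatti \cite{MP} reached much more general domains. Under regularity hypotheses and a joint capacitary porosity condition, they showed that the common part of two caloric measures has flat tangent measures and parabolic dimension $n+1$. They did not obtain rectifiability. The right notion of rectifiability, covering by \emph{regular} Lip$(1,1/2)$ graphs, has emerged from \cite{LM,BHMN,BEFS}; see also \cite{Ko,BGHH}.

These two-phase results all compare measures that run in the same direction of time. But the caloric and adjoint caloric measures of a domain can be mutually singular, even above a Lip$(1/2)$ curve \cite{KW}. So there is a second two-phase problem, between the caloric measure of $\Omega^+$ and the adjoint caloric measure of $\Omega^-$. It is the natural one for interfaces $t=f(x)$, like those in \cite{He}, which are reached from the future by one process and from the past by the other. Its answer has to be different: if $\Omega^\pm=\{\pm t>0\}$, both measures are Gaussians on the same hyperplane, of dimension $n$. The methods have to change too. In \cite{MP} the difference of the two Green functions blows up to a solution of a linear equation, and the argument rests on unique continuation and on caloric polynomials. Here it blows up to a possibly discontinuous solution of
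\begin{equation}\label{eq:fb}
\Delta U+\partial_t|U|=0 .
\end{equation}
Equations whose time direction depends on the sign of the solution also arise for recirculating flows \cite{DMR}. We have not found this two-phase problem in the literature.

We write $z=(x,t)=(x',x_n,t)$ and $\|z\|=\max(|x|,|t|^{1/2})$. The open balls of this metric are the cylinders $C_r(z)$, and its Hausdorff measures are $\cH^s$, with $\cH^n$ normalized to be Lebesgue measure on $\{t=0\}$. A set is \emph{horizontal} if $|t-s|\le|x-y|^2$ for any two of its points $(x,t)$, $(y,s)$; compare \cite{Ma}. Such a set projects isometrically into $\R^n$. A \emph{regular graph} is a set $\{x_n=A(x',t)\}$, in some orthonormal coordinates of $\R^n$, where $A$ is Lipschitz for the parabolic metric and $D_t^{1/2}A$ is in parabolic BMO.

Let $B$ be Brownian motion in $\R^n$, and put $Z_s=(x+\sqrt2B_s,t-s)$ and $Z^*_s=(x+\sqrt2B_s,t+s)$. The \emph{caloric measure} of an open set with pole $(x,t)$ is the exit distribution of $Z$, and the \emph{adjoint caloric measure} is that of $Z^*$. The corresponding Green function is the occupation density before the exit. We extend it by zero and then take its upper semicontinuous regularization.

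\begin{main}\label{thm:I}
Let $\Omega^\pm\subset\R^{n+1}$, $n\ge1$, be disjoint open sets. Let $\omega^+$ be a caloric measure of $\Omega^+$ and $\omega^-$ an adjoint caloric measure of $\Omega^-$, with Green functions $G_\pm$. Put $D=\{G_+>0\}\cap\{G_->0\}$.
\begin{enumerate}
\item[(a)] $D$ is a countable union of horizontal sets, and $\omega^\pm|_D=G_\pm\,\cH^n|_D$.
\item[(b)] Suppose that $\omega^+$ and $\omega^-$ are mutually absolutely continuous on a Borel set $E$. Then, up to an $\omega^\pm$-null set, $E\setminus D$ is a countable union of compact subsets $F_i$ of regular graphs $\Gamma_i$, and on each $F_i$ both measures are mutually absolutely continuous with $\cH^{n+1}$.
\end{enumerate}
\end{main}

The union of the sets $D$ over all poles is the set $D(\Omega^+,\Omega^-)$ of points from which $Z^*$ stays in $\Omega^+$, and $Z$ stays in $\Omega^-$, for all small positive times. It is described geometrically by the convergence of two Wiener integrals \cite{EG}. The horizontal piece need not live on countably many time slices. For instance, let $K\subset\R$ be a Cantor set of positive length, and let $h$ be smooth with $0<h'\le\dist(\cdot,K)^2$ off $K$. Take $\Omega^\pm=\{\pm(t-h(x_1))>0\}$. By the law of the iterated logarithm, every boundary point with $x_1\in K$ lies in $D(\Omega^+,\Omega^-)$, although $h$ is injective. The rest of the boundary is locally a regular graph, so both pieces are present.

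Our second result is a parabolic form of the theorem of \cite{BCGJ}. Let $\Cp$ denote thermal capacity. For a regular graph $\Gamma=\{x_n=A(x',t)\}$, let $\Gamma(\Omega^+,\Omega^-)$ be the set of $z\in\Gamma$ such that, for some $\kappa>0$,
\begin{equation}\label{eq:wiener}
\int_0^1\Big[\Cp\big(\overline{C_{\kappa r}(z+re_n)}\setminus\Omega^+\big)+\Cp\big(\overline{C_{\kappa r}(z-re_n)}\setminus\Omega^-\big)\Big]\frac{dr}{r^{n+1}}<\infty .
\end{equation}
This says that $\Omega^+$ and $\Omega^-$ fill opposite cones at $z$, up to a set of summable capacity.

\begin{main}\label{thm:II}
Let $\Omega^\pm\subset\R^{n+1}$ be disjoint open sets.
\begin{enumerate}
\item[(a)] A Borel set $F\subset\Gamma(\Omega^+,\Omega^-)$ with $\cH^{n+1}(F)>0$ has positive caloric measure and positive adjoint caloric measure, in $\Omega^+$ and in $\Omega^-$, for suitable poles. Conversely, in Theorem \ref{thm:I} one can take $F_i\subset\Gamma_i(\Omega^+,\Omega^-)$.
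\item[(b)] The caloric measures of $\Omega^+$ and the adjoint caloric measures of $\Omega^-$ are mutually singular for all poles if and only if $\cH^n(D(\Omega^+,\Omega^-))=0$ and $\cH^{n+1}(\Gamma(\Omega^+,\Omega^-))=0$ for every regular graph $\Gamma$.
\item[(c)] The caloric measures of $\Omega^+$ and of $\Omega^-$ are mutually singular for all poles if and only if $\cH^{n+1}(\Gamma(\Omega^+,\Omega^-))=0$ for every regular graph $\Gamma$.
\end{enumerate}
\end{main}

Thus, away from $D(\Omega^+,\Omega^-)$, the two-phase set does not see the direction of time, in contrast with the one-sided examples of \cite{KW}.

Both theorems come from a statement about subsolutions. For $c\in\R\setminus\{0\}$ let $H_c=\Delta-c\,\partial_t$. Fix $c_+,c_-\ne0$ and write $H_\pm=H_{c_\pm}$. A \emph{pair} in an open set consists of two functions $u_\pm\in L^1_\loc$ with
\[
u_\pm\ge0,\qquad \mu_\pm:=H_\pm u_\pm\ge0,\qquad u_+u_-=0\ \text{ a.e.}
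\]
We always use the upper semicontinuous representatives that satisfy the sub-mean value property.

\begin{main}\label{thm:III}
Let $(u_+,u_-)$ be a pair and $D=\{u_+>0\}\cap\{u_->0\}$. Then $D$ is a countable union of horizontal sets, it is empty if $c_+c_->0$, and $\mu_\pm|_D=|c_\pm|\,u_\pm\cH^n|_D$. Moreover, assertion \textup{(b)} of Theorem \ref{thm:I} holds for $\mu_+$ and $\mu_-$.
\end{main}

The case $c_+=c_-$ gives rectifiability in the setting of \cite{MP}, without the hypotheses made there. We also get Tsirelson's theorem on triple points \cite{Ts,TV} with arbitrary time directions. For three caloric measures of quasi-regular sets it is \cite[Theorem II]{MP}.

\begin{corollary}\label{cor:triple}
Given three pairwise disjoint open sets, choose a caloric or an adjoint caloric measure for each. A set on which the three measures are mutually absolutely continuous is null for all of them.
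\end{corollary}

We do not treat the comparison between the caloric and the adjoint caloric measure of a \emph{single} open set.

\subsection*{Discussion of the proofs}
We do not try to classify the solutions of \eqref{eq:fb}. In Section \ref{sec:blow} we show only that a blow-up is horizontal or has a flat tangent \emph{somewhere}. The flat point is found by touching one phase with a smooth domain, as in Caffarelli's theory \cite{CS}, and Preiss's principle \cite{Pr} on tangents of tangents carries it back to the original pair.

Section \ref{sec:flat} improves flatness by compactness, in the manner of Allard \cite{Al}. The key is a Caccioppoli inequality that holds for all signs of $c_\pm$. The linearized equation changes its time direction across a plane, but it still has interior regularity.

The density $d\mu_+/d\mu_-$ is only measurable, so the errors in this step are not summable in total variation. In Section \ref{sec:square} we expand them in martingale differences and obtain a square function estimate. The criterion of \cite{BGHH} would turn such an estimate into rectifiability if we had density bounds, but we do not. Section \ref{sec:graph} therefore builds the graph, following the scheme of \cite{DS,DT}, and controls slope and density together along a random walk. For the Euclidean analogue of this passage see \cite{ATT}. The main theorems are proved in Section \ref{sec:main}.

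\section{Preliminaries and notation}

Constants depend on $n$ and $c_\pm$ unless we say otherwise. We write $C_r=C_r(0)$ and $\delta_r(x,t)=(rx,r^2t)$. The gradient $\nabla$ is spatial, and ``Lipschitz'' refers to the parabolic metric. A \emph{rescaling} of a pair is a pair $u_\pm(z+\delta_r\,\cdot)/M$. The differentiation theorems for Radon measures hold for the cylinders $C_r(z)$, by \cite{It}.

We collect some standard facts; see \cite{Do,Wa}.

\begin{lemma}\label{lem:std}
Let $u\ge0$ and $\mu=H_cu\ge0$.
\begin{enumerate}
\item[(a)] $\sup_{C_r(z)}u+r^{-n}\mu(C_r(z))\lesssim\fint_{C_{2r}(z)}u$.
\item[(b)] A family of such functions that is bounded in $L^1_\loc$ is precompact in $L^2_\loc$. Along convergent sequences the measures converge weakly.
\item[(c)] $\nabla u\in L^2_\loc$ and $H_c(u^2)\ge2|\nabla u|^2$.
\item[(d)] As $r\to0$, the functions $u(z+\delta_r\,\cdot)$ are locally bounded and tend to $u(z)$ in $L^1_\loc(\{ct<0\})$.
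\item[(e)] If $u$ has polynomial growth in $\R^{n+1}$ and vanishes in a slab around time $s$, then it vanishes in $\{c(t-s)>0\}$. A solution with polynomial growth in $\{ct<0\}$ is a polynomial, and it is constant if it is nonnegative.
\end{enumerate}
\end{lemma}

Here (c) follows by mollification, and (d) from upper semicontinuity and the sub-mean value property on heat balls.

\begin{lemma}\label{lem:LP}
Let $0<\theta<1$ and $r_k=\theta^k$. Let $d_k$, $k\ge1$, be smooth functions on $\R^{n-1}\times\R$, and put
\[
b_k=r_k^{-1}|d_k|+|\nabla d_k|+r_k|\nabla^2d_k|+r_k|\partial_td_k| .
\]
Suppose that $\sum_kb_k^2\le\eta^2$ everywhere. Then $A=\sum_kd_k$ satisfies $|A(x',t)-A(x',s)|\lesssim_\theta\eta|t-s|^{1/2}$, $D_t^{1/2}A\in\mathrm{BMO}$, and $\|\nabla A\|_2^2\lesssim_\theta\sum_k\|b_k\|_2^2$.
\end{lemma}

\begin{proof}
The first bound follows from $|d_k(x',t)-d_k(x',s)|\lesssim\eta\min(r_k,|t-s|/r_k)$. Since $\sum_kr_k^2/(1+r_k^4s^2)\lesssim1/|s|$, the Cauchy--Schwarz inequality on the Fourier side gives
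\begin{equation}\label{eq:orth}
\Big\|D_t^{1/2}\sum h_k\Big\|^2_{L^2(dt)}\lesssim\sum\big(r_k^{-2}\|h_k\|_2^2+r_k^2\|\partial_th_k\|_2^2\big).
\end{equation}
The same holds in $L^2(dx')$ with $\nabla$ and $\nabla^2$ in place of $D_t^{1/2}$ and $\partial_t$, which proves the last bound.

Recall that $D_t^{1/2}h(t)=C\int(h(t)-h(s))|t-s|^{-3/2}ds$. Fix a parabolic ball of radius $r$, with time interval $J$. For $r_k>r$, the oscillation of $D_t^{1/2}d_k$ on the ball is $O((r/r_k)^{1/2})$. Let $A'=\sum_{r_k\le r}d_k$, so that $|A'|\lesssim r$. Let $\chi(t)$ be a standard cutoff, equal to $1$ on $2J$ and supported in $3J$. Then $D_t^{1/2}((1-\chi)A')$ is bounded on the ball. By \eqref{eq:orth} with $h_k=\chi d_k$, the quadratic mean of $D_t^{1/2}(\chi A')$ on the ball is bounded as well.
\end{proof}

For a pair we put $\sigma=\mu_++\mu_-$ and $g=d\mu_+/d\sigma$. The pair is \emph{balanced} if $\mu_+=\mu_-$. A point $z$ is \emph{good} if $\limsup_{r\to0}r^{-n-2}\sigma(C_r(z))>0$ and, for some $h\in(0,\infty)$,
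\[
|\mu_+-h\mu_-|(C_r(z))=o\big(\sigma(C_r(z))\big).
\]
If $\mu_+$ and $\mu_-$ are mutually absolutely continuous on $E$, then $\sigma$-almost every point of $E$ is good. To \emph{normalize at $z$} is to multiply $u_-$ by $h$. After this, a \emph{blow-up} at $z$ is an $L^1_\loc(\R^{n+1})$ limit of rescalings centered at $z$, with radii tending to zero. Every blow-up is a balanced pair.

There are two model pairs. If $\ell(x)$ is affine with $|\nabla\ell|=1$, the \emph{planar} pair $(a_+\ell^+,a_-\ell^-)$ has measures $a_\pm\fm_\ell$, where $\fm_\ell$ is the product of Euclidean surface measure on $\{\ell=0\}\subset\R^n$ with $dt$. If $c_+c_-<0$, the \emph{horizontal} pair $u_\pm=a|c_\pm|^{-1}\mathbf 1_{\{c_\pm(t-t_0)<0\}}$ has both measures equal to $a\,dx\otimes\delta_{t_0}$. The distance to planar pairs is measured by the \emph{excess}
\[
X(z,r)=\inf\ \frac1r\Big(\fint_{C_r(z)}\Big|\frac{u_+}{a_+}-\frac{u_-}{a_-}-\ell\Big|^2\Big)^{1/2},
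\]
the infimum being over $a_\pm>0$ and $\ell$ as above with $|\ell(z)|\le r/4$. It does not change when $u_+$ or $u_-$ is multiplied by a constant.

\section{Blow-ups of pairs}\label{sec:blow}

We say that $u_+$ \emph{dominates} in $C_r(z)$ if $\fint_{C_r(z)}(|u_+-k|+u_-)\le\eta_1k$ for some $k>0$, where $\eta_1$ is the constant of the next lemma. The definition for $u_-$ is symmetric.

\begin{lemma}\label{lem:dom}
There is $\eta_1>0$ with the following property. Suppose that $u_+$ dominates in $C_r(z)$ and that $\mu_+(C_\rho(z))\le2\mu_-(C_\rho(z))$ for all $\rho\le r$. Then $u_+(z)>0$, and both $\sup_{C_\rho(z)}u_-$ and $\sigma(C_\rho(z))$ are $O(\rho^N)$ for every $N$.
\end{lemma}

\begin{proof}
Take $z=0$ and $r=k=1$. Let $\rho_j=\vartheta^j$ with $\vartheta$ small. Put $m_j=\fint_{C_{\rho_j}}u_-$ and $\alpha_j=\fint_{C_{\rho_j}}|u_+-k_j|$, where $k_0=1$ and the other $k_j$ are chosen below.

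By Lemma \ref{lem:std}(a), $\mu_+(C_{\rho_j/2})\lesssim\rho_j^nm_j$. So in $C_{\rho_j/2}$ we have $u_+=w-p$, where $H_+w=0$ and the heat potential $p$ has mean $\lesssim m_j$. Put $k_{j+1}=w(0)$. Interior estimates give $|k_{j+1}-k_j|\lesssim\alpha_j+m_j$ and, once $\vartheta$ is fixed small enough,
\[
\alpha_{j+1}\le\tfrac14\alpha_j+Cm_j .
\]
While $k_j\ge1/2$, the set $\{u_->0\}$ fills a fraction at most $2\alpha_j$ of $C_{\rho_j}$. Hence Lemma \ref{lem:std}(a) gives
\[
m_{j+1}\le C\alpha_jm_j .
\]
If $\eta_1$ is small, it follows by induction that $\alpha_j+4Cm_j\lesssim2^{-j}\eta_1$ and $k_j\ge1/2$. Then $m_{j+1}\lesssim2^{-j}m_j$, so $m_j$ decays faster than every power of $\rho_j$. The conclusions follow from Lemma \ref{lem:std}(a) and upper semicontinuity.
\end{proof}

We use the lemma in two ways.
\begin{enumerate}
\item[(D1)] If $z$ is good and the pair is normalized at $z$, then neither function dominates in $C_r(z)$ for small $r$.
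\item[(D2)] If the pair is balanced and $\fint_{C_r(z)}(|u_+-k|+u_-)\le2^{-n-2}\eta_1k$, then $u_+>0$ and $u_-=0$ in $C_{r/2}(z)$. Indeed, the lemma applies at every point of that cylinder.
\end{enumerate}

\begin{proposition}\label{prop:class}
Let $(v_+,v_-)$ be a nonzero balanced pair in $\R^{n+1}$ with polynomial growth. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] One function is constant and the other is zero.
\item[(ii)] The pair is horizontal.
\item[(iii)] A planar pair $(\ell^+,\ell^-)$ with $\ell(0)=0$ is an $L^1_\loc$ limit of rescalings of $(v_+,v_-)$, with arbitrary centers and radii.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mu$ be the common measure. Let $O_\pm$ be the open set of points near which $v_\pm>0$ and $v_\mp=0$. In $O_\pm$ we have $\mu=0$, so $v_\pm$ is a smooth solution there. By (D2), applied at Lebesgue points, $v_\pm=0$ a.e.\ outside $O_\pm$.

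\emph{Case 1: $O_\pm=\R^n\times T_\pm$ for some sets $T_\pm\subset\R$.} If one of these is empty, then $\mu=0$, and (i) holds by Lemma \ref{lem:std}(e). Otherwise the same lemma gives $c_+(t_--t_+)>0$ and $c_-(t_+-t_-)>0$ for all $t_\pm\in T_\pm$. So $c_+c_-<0$, and there is $t_0$ such that $v_\pm$ vanishes in $\{c_\pm(t-t_0)>0\}$. Then $\mu$ is supported in $\{t=t_0\}$. By Lemma \ref{lem:std}(e), $v_\pm$ is constant in $\{c_\pm(t-t_0)<0\}$, and (ii) holds.

\emph{Case 2: some slice $\{t=s\}$ meets $O_+$ (say) without being contained in it.} We prove (iii) in three steps.

\emph{Step 1: a touching point.} Consider the domains
\[
\{|x-x_0|<\rho+\lambda(\tau^2-(t-s)^2),\ |t-s|<\tau\},\qquad\lambda\ge0,
\]
where $x_0,\rho,\tau$ are chosen so that for $\lambda=0$ the closure lies in $O_+$. Increase $\lambda$ until the closure first contains a point outside $O_+$. This point lies on the lateral boundary, and we move it to the origin. After a rotation there is a smooth function $\varrho$ near $0$ with $\varrho(0)=0$, $\nabla\varrho(0)=e_n$ and $\{\varrho>0\}\subset O_+$, while $0\notin O_+$.

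Put $\psi=\varrho-|x|^2-t^2$. If $\Lambda$ is large, then $H_\pm e^{\Lambda\psi}\ge0$ in a small Euclidean ball $\mathcal B$ around $0$. We apply the maximum principle twice. In $\mathcal B\cap\{\psi>0\}$ it gives $v_+\ge\kappa(e^{\Lambda\psi}-1)$ for some $\kappa>0$. In $\mathcal B\cap\{\psi<\varepsilon\}$ it gives $v_-\le N(1-e^{\Lambda(\psi-\varepsilon)})$, with $N$ independent of $\varepsilon$; note that $v_-=0$ where $\varrho>0$. Letting $\varepsilon\to0$ and renaming the constants, we get near $0$
\begin{equation}\label{eq:barrier}
v_+\ge\kappa x_n-N\|z\|^2,\qquad v_-\le Nx_n^-+N\|z\|^2 .
\end{equation}

\emph{Step 2: linear growth.} We claim that $M(\rho)=\fint_{C_\rho}v_+=O(\rho)$. If not, there are $\rho_j\to0$ such that $M(\rho_j)/\rho_j\to\infty$ and $M(\rho)/\rho\le M(\rho_j)/\rho_j$ for $\rho_j\le\rho\le1$. By \eqref{eq:barrier}, a subsequence of $v_\pm(\delta_{\rho_j}\cdot)/M(\rho_j)$ converges to a balanced pair $(w,0)$ with linear growth. Then $H_+w=0$, so $w\equiv1$. By (D2), $0\in O_+$, a contradiction.

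Hence a subsequence of $v_\pm(\delta_\rho\,\cdot)/\rho$ converges, as $\rho\to0$, to a balanced pair with
\begin{equation}\label{eq:lin}
\kappa x_n^+\le w_+\le N\|z\|,\qquad w_-\le Nx_n^- .
\end{equation}

\emph{Step 3: a second blow-up.} Let $\mu'$ be the measure of $(w_+,w_-)$. Put $P=\{c_-t<0\}$ and
\[
\Phi(x,t)=x_n^-\,|t|^{-1-n/2}\exp\big(-|c_-||x|^2/(4|t|)\big).
\]
Then $(\Delta+c_-\partial_t)\Phi=0$ in $P\cap\{x_n<0\}$. Test $\mu'=H_-w_-$ against $\Phi\chi(t)$, where $\chi$ has compact support in $\{c_-t<0\}$. If we smooth the factor $x_n^-$, the bound $w_-\le Nx_n^-$ shows that the plane $\{x_n=0\}$ contributes nothing. Thus
\[
\int\Phi\chi\,d\mu'=c_-\int w_-\Phi\chi'\lesssim N\int|\chi'|\,dt ,
\]
and so $\int_P\Phi\,d\mu'<\infty$. As $\Phi$ is homogeneous of degree $-n-1$, the measures of the pairs $w_\pm(\delta_\rho\,\cdot)/\rho$ tend to zero on compact subsets of $P\cap\{x_n<0\}$.

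Let $(\tilde w_+,\tilde w_-)$ be a limit of these pairs as $\rho\to0$. It satisfies \eqref{eq:lin}, and $\tilde w_-$ is a solution in $P\cap\{x_n<0\}$. By odd reflection and Lemma \ref{lem:std}(e), $\tilde w_-=\alpha x_n^-$ in $P$ for some $\alpha\ge0$.

If $\alpha=0$, then $\tilde w_-\equiv0$ by Lemma \ref{lem:std}(e). So $\tilde w_+$ is an entire solution, hence constant, contradicting \eqref{eq:lin}. Thus $\alpha>0$. In $P$, the function $\tilde w_+-\alpha x_n^+$ is a solution of $H_+$ that vanishes for $x_n<0$. It is analytic in $x$, so it vanishes in $P$. Translating in time deeper and deeper into $P$, and using a diagonal argument, we obtain (iii).
\end{proof}

We call $z=(x,t)$ a \emph{horizontal point} if, for both signs, the fraction of $\{(y,s)\in C_r(z):c_\pm(s-t)<0\}$ on which $u_\pm$ vanishes tends to $0$ with $r$. Such points exist only if $c_+c_-<0$.

\begin{lemma}\label{lem:hor}
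The horizontal points are covered by countably many horizontal sets. Every point of $D=\{u_+>0\}\cap\{u_->0\}$ is horizontal, and $\mu_\pm|_D=|c_\pm|u_\pm\cH^n|_D$.
\end{lemma}

\begin{proof}
Let $D_m$ be the set where both fractions are below a small dimensional constant for all $r\le1/m$. Suppose that $(x,t),(y,s)\in D_m$ and $|x-y|^2<t-s=r^2<(2m)^{-2}$. The box $B_r(x)\times(s,t)$ is a definite part of the lower half of $C_{2r}(x,t)$, and of the upper half of $C_{2r}(y,s)$. So both $u_+$ and $u_-$ are positive on most of it, which is impossible. Hence the subsets of $D_m$ with small diameter are horizontal.

Let $z\in D$. By Lemma \ref{lem:std}(d), $z$ is a horizontal point, and by disjointness $u_\pm(z+\delta_r\,\cdot)\to u_\pm(z)\mathbf 1_{\{c_\pm t<0\}}$ in $L^1_\loc(\R^{n+1})$. Therefore
\[
\mu_\pm(C_r(z))/|B_r|\to|c_\pm|\,u_\pm(z)\in(0,\infty).
\]
On a horizontal Borel subset of $D$, the density theorems show that $\mu_\pm$ is equivalent to $\cH^n$. The density is identified by differentiating the projection of $\mu_\pm$ to $\R^n$.
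\end{proof}

\begin{proposition}\label{prop:dich}
For $\sigma$-almost every good point $z\notin D$ we have $\liminf_{r\to0}X(z,r)=0$.
\end{proposition}

\begin{proof}
Let $S$ be the set of good points with $X(z,r)\ge1/m$ for all $r\le1/m$. We must show that $\sigma(S\setminus D)=0$. Let $z\in S$ be a $\sigma$-density point of $S$, and normalize at $z$. Let $(v_+,v_-)$ be a nonzero blow-up at $z$ with polynomial growth, along radii $r_j$.

Suppose that (iii) of Proposition \ref{prop:class} holds. Given $\varepsilon>0$, there is a cylinder $C_\rho(y)$ in which $(v_+,v_-)$, suitably rescaled, is $\varepsilon$-close in $L^2$ to a planar pair centered at $y$, and such that its measure charges $C_{\varepsilon\rho}(y)$. As $z$ is a density point, for large $j$ there is $z_j\in S\cap(z+\delta_{r_j}C_{\varepsilon\rho}(y))$. Then $X(z_j,\rho r_j/2)\lesssim\varepsilon$, which is a contradiction for small $\varepsilon$. By (D1), alternative (i) is impossible too, and so is a horizontal pair with $t_0\ne0$. Hence the blow-up is horizontal with $t_0=0$.

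Let $M(r)=\fint_{C_r(z)}(u_++u_-)$ and fix a small $r_0$. Call a dyadic radius $r\le r_0$ \emph{doubling} if $M(r')\le(r'/r)^3M(r)$ for all dyadic $r'\in[r,r_0]$. Since $z$ is good, Lemma \ref{lem:std}(a) shows that $M(r)/r^3$ is unbounded. So there are arbitrarily small doubling radii.

Along any sequence of doubling radii tending to zero, the rescalings by $M(r)$ subconverge to a nonzero blow-up with cubic growth. It is horizontal, so $M(r/2)/M(r)\to1$. Thus $r/2$ is doubling whenever $r$ is doubling and small. It follows that all small dyadic radii are doubling, and that the rescalings converge to a horizontal pair. In particular $z$ is a horizontal point.

By Lemma \ref{lem:hor}, almost all of $S$ lies in a set of $\sigma$-finite $\cH^n$ measure. Hence $\limsup_{r\to0}r^{-n}\sigma(C_r(z))>0$ for almost every $z\in S$, and then $\limsup_{r\to0}M(r)>0$. In view of the horizontal limit and Lemma \ref{lem:std}(d), this forces $u_\pm(z)>0$.
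\end{proof}

\section{Improvement of flatness}\label{sec:flat}

When $X(z,r)$ is small, the infimum is attained. We fix a Borel choice of minimizers $a_\pm(z,r)$ and $\ell_{z,r}$, and put $a(z,r)=a_+(z,r)+a_-(z,r)$.

\begin{lemma}\label{lem:comp}
Let $X=X(z,r)$ be small, with minimizers $a_\pm$ and $\ell$. If $\chi\in C_c^\infty(C_r(z))$ and $|\nabla^2\chi|+|\partial_t\chi|\le r^{-2}$, then
\begin{equation}\label{eq:meas}
\Big|\int\chi\,d\mu_\pm-a_\pm\int\chi\,d\fm_\ell\Big|\lesssim a_\pm r^{n+1}X .
\end{equation}
Let $C_{r'}(z')\subset C_r(z)$ with $r'\ge\kappa r$, and put $X'=X(z',r')$. If $|\ell(z')|\le r'/4$, then $X'\lesssim_\kappa X$. If $X$ and $X'$ are both small in terms of $\kappa$, then the minimizers satisfy
\begin{equation}\label{eq:planes}
|\nabla\ell-\nabla\ell'|+r^{-1}|\ell(z')-\ell'(z')|+|\log(a/a')|\lesssim_\kappa X+X' .
\end{equation}
\end{lemma}

\begin{proof}
By disjointness, $u_\pm/a_\pm$ is within $rX$ of $\ell^\pm$ in quadratic mean. This gives \eqref{eq:meas}. The bound for $X'$ holds because $\ell$ is admissible in $C_{r'}(z')$.

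Next, the sets $\{\ell>0\}$ and $\{\ell'>0\}$ nearly coincide in $C_{r'}(z')$, since both nearly coincide with $\{u_+>0\}$. So there is a cylinder of radius comparable to $r$ on which $\ell,\ell'\gtrsim r$. There the affine functions $a_+\ell$ and $a_+'\ell'$ differ by $O(r(a_+X+a_+'X'))$ in quadratic mean, and hence so do their coefficients. Together with the same argument on the other side, this proves \eqref{eq:planes}.
\end{proof}

Let $c(x_n)=c_\pm$ for $\pm x_n>0$. The linearized equation is $\Delta w=\partial_t(c\,w)$.

\begin{lemma}\label{lem:linear}
Suppose that $w,\nabla w\in L^2(C_1)$ and $\Delta w=\partial_t(cw)$. Then there is an affine function $l(x)$ with $|l(0)|+|\nabla l|\lesssim\|w\|_2$ and $|w-l|\lesssim\|w\|_2\|z\|^2$ in $C_{1/2}$.
\end{lemma}

\begin{proof}
After mollifying in $(x',t)$, we may assume that all derivatives of $w$ in these variables are again solutions of the same kind. The usual energy estimate does not use the sign of $c$. It gives $\|\nabla w\|_{L^2(C_\rho)}\lesssim(R-\rho)^{-1}\|w\|_{L^2(C_R)}$ for $1/2\le\rho<R<1$.

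Apply this to $w_t$, and use the Sobolev inequality on segments parallel to $e_n$. For $\delta\le(R-\rho)/4$ we get
\[
\int_{C_\rho\cap\{|x_n|<\delta\}}w_t^2\lesssim\frac{\delta}{R-\rho}\int_{C_R}w_t^2 .
\]
On the rest of $C_\rho$, interior estimates for $H_\pm$ bound $\int w_t^2$ by $C\delta^{-4}\|w\|_2^2$. Taking $\delta$ to be a small multiple of $R-\rho$, we find
\[
\int_{C_\rho}w_t^2\le\frac12\int_{C_R}w_t^2+C(R-\rho)^{-4}\|w\|_2^2 .
\]
The standard iteration now bounds $w_t$ locally in $L^2$ by $\|w\|_2$.

Repeating the argument, we bound all $(x',t)$-derivatives of $w$ and of $\nabla w$ locally in $L^2$. The equation then does the same for $\partial_n^2w$. By the Sobolev inequality and the equation, $|w|+|\nabla w|+|w_t|+|\nabla^2w|\lesssim\|w\|_2$ in $C_{1/2}$. Take $l$ to be the first order Taylor polynomial in $x$.
\end{proof}

Fix $\varphi\in C_c^\infty(C_{3/4})$ with $0\le\varphi\le1$ and $\varphi=1$ on $C_{1/2}$. For a signed measure $\nu$, let $\|\nu\|_*$ be the supremum of $\int\chi\,d\nu$ over $1$-Lipschitz functions $\chi$ supported in $C_{3/4}$.

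\begin{lemma}\label{lem:improve}
There is $C_0$ such that for every $\theta\in(0,1/100]$ there is $\lambda_0>0$ with the following property. Let $(u_+,u_-)$ be a pair in $C_1$, and put $U=u_+-u_-$ and $\nu=\mu_+-\mu_-$. Let $|\nabla\ell|=1$, $|\ell(0)|\le\theta$ and $0<\lambda\le\lambda_0$, and suppose that
\[
\|U-\ell\|_{L^2(C_1)}\le\lambda,\qquad\Big|\int\varphi\ell\,d\nu\Big|\le\lambda^2,\qquad\|\nu\|_*\le\lambda_0\lambda .
\]
Then there is an affine $\ell'(x)$ with $|\ell'-\ell|\le C_0\lambda$ in $C_1$ and $\big(\fint_{C_\theta}|U-\ell'|^2\big)^{1/2}\le C_0\theta^2\lambda$.
\end{lemma}

\begin{proof}
Put $W=U-\ell$, $\beta(s)=c(s)s$ and $B(s)=s\beta(s)/2$. Then $\Delta U-\partial_t\beta(U)=\nu$.

\emph{Step 1: a Caccioppoli inequality.} Lemma \ref{lem:std}(c), applied to both functions, gives
\[
\int\varphi|\nabla U|^2\le\frac12\int U^2\Delta\varphi+\int B(U)\varphi_t .
\]
Testing the equation against $\varphi\ell$ gives
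\[
-2\int\varphi\,\nabla U\cdot\nabla\ell=\int\varphi\ell\,d\nu-\int U\ell\,\Delta\varphi-\int\beta(U)\ell\,\varphi_t .
\]
Also $\int\varphi=\frac12\int\ell^2\Delta\varphi$ and $\int B(\ell)\varphi_t=0$. Adding these relations, we get
\[
\int\varphi|\nabla W|^2\le\frac12\int W^2\Delta\varphi+\int\big(B(U)-\beta(U)\ell+B(\ell)\big)\varphi_t+\int\varphi\ell\,d\nu .
\]
The expression in brackets equals $\int_\ell^U(s-\ell)c(s)\,ds=O(W^2)$. Hence $\|\nabla W\|_{L^2(C_{1/2})}\lesssim\lambda$.

\emph{Step 2: the nonlinear term.} Rotate and translate so that $\ell=x_n$. The old $C_\theta$ now lies in $C_{2\theta}$, and the old $C_{1/2}$ contains the box $\mathcal Q=\{|x'|,|x_n|,|t|^{1/2}<1/4\}$. We have
\begin{equation}\label{eq:W}
\Delta W-\partial_t(cW)=\nu+(c_+-c_-)\,\partial_tN,\qquad N=u_-\mathbf 1_{\{x_n>0\}}+u_+\mathbf 1_{\{x_n<0\}} .
\end{equation}
Where $N>0$ we have $|W|=N+|x_n|$. The Sobolev inequality in $x_n$ and Step 1 therefore give
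\[
\int_{\mathcal Q}N\le2\int\sup_{|x_n|<1/4}W^2\,dx'dt\lesssim\lambda^2 .
\]
On each side of the plane, $N$ is a nonnegative subsolution. By Lemma \ref{lem:std}(a), $N=O(\lambda^2)$ uniformly on compact subsets of $\mathcal Q\setminus\{x_n=0\}$.

\emph{Step 3: compactness.} Suppose that the lemma fails for a sequence with $\lambda_0\to0$, and put $w=W/\lambda$. Let $\psi(x)$ be a test function supported on one side of the plane, and let $f(t)=\int w\psi\,dx$. By \eqref{eq:W}, $c_\pm f'$ is the sum of three terms.
\begin{itemize}
\item The term $\int w\Delta\psi\,dx$ is bounded in $L^2(dt)$.
\item The term coming from $N$ tends to zero in $H^{-1}_\loc(dt)$, by Step 2.
\item So does the term coming from $\nu$, because $\psi(x)\chi(t)$ is Lipschitz with constant $\lesssim_\psi\|\chi'\|_2$.
\end{itemize}
So the functions $f$ are precompact in $L^2_\loc(dt)$. The functions $\psi$ span a dense subspace of $L^2(dx)$, and $\nabla w$ is bounded in $L^2$. By Rellich's theorem in $x$, a subsequence of the $w$ converges strongly in $L^2_\loc(\mathcal Q)$.

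The limit solves the linearized equation in $C_{1/4}$, by \eqref{eq:W}. Let $l$ be given by Lemma \ref{lem:linear}, rescaled. Then $\ell'=\ell+\lambda l$ satisfies the conclusion for late terms of the sequence, if $C_0$ is large enough. This is a contradiction.
\end{proof}

Let $\varphi_{z,r}=\varphi(\delta_{1/r}(\cdot-z))$. For $\gamma\in[1/4,3/4]$ put $\nu_\gamma=(g-\gamma)\sigma=(1-\gamma)\mu_+-\gamma\mu_-$. With $a=a(z,r)$ and $\ell=\ell_{z,r}$, define
\[
\cE=\frac1{ar^{n+1}}\sup_\chi\int\chi\,d\nu_\gamma,\qquad T=\frac1{ar^{n+2}}\Big|\int\varphi_{z,r}\,\ell\,d\nu_\gamma\Big| ,
\]
the supremum being over $r^{-1}$-Lipschitz functions supported in $C_{3r/4}(z)$.

\begin{proposition}\label{prop:decay}
There are $\theta\in(0,1/1000]$ and $\eta_0>0$ such that, if $X(z,r)+\cE+T\le\eta_0$ and $|\ell_{z,r}(z)|\le\theta r/8$, then
\[
X(z,\theta r)^2\le\tfrac14X(z,r)^2+C(\cE^2+T).
\]
\end{proposition}

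\begin{proof}
Take $z=0$ and $r=a=1$, and write $X=X(0,1)$. By \eqref{eq:meas},
\[
\int\varphi\,d\nu_\gamma=(a_+-\gamma)\int\varphi\,d\fm_\ell+O(X),
\]
so $|a_+-\gamma|\lesssim X+\cE$. Hence the pair $(u_+/\gamma,\,u_-/(1-\gamma))$ satisfies $\|U-\ell\|_2\lesssim X+\cE$. Its measure $\nu$ is $\nu_\gamma/(\gamma(1-\gamma))$.

Lemma \ref{lem:improve} therefore applies with any small $\lambda>C_1(X+\cE/\lambda_0+T^{1/2})$, where $C_1$ does not depend on $\theta$. If $\eta_0$ is small, then $\ell'/|\nabla\ell'|$ is admissible in $C_\theta$, and so $X(0,\theta)\le2C_0\theta\lambda$. Choose first $\theta\le(8C_0C_1)^{-1}$, and then $\eta_0$.
\end{proof}

From now on $\theta$ is fixed, constants may depend on it, and $r_k=\theta^k$. A good point is \emph{flat} if $X(z,r)\to0$ and $\ell_{z,r}(z)=o(r)$ as $r\to0$.

\begin{corollary}\label{cor:flat}
A good point with $\liminf_{r\to0}X(z,r)=0$ is flat.
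\end{corollary}

\begin{proof}
Normalize at $z$. Along any sequence of radii $r\to0$ with $X(z,r)\to0$, we have $\ell_{z,r}(z)=o(r)$. Otherwise the rescalings would subconverge in $C_1$ to a nonzero balanced planar pair whose plane misses the origin, against (D1).

Take $\gamma=1/2$. By \eqref{eq:meas}, whenever $X(z,r)$ is small,
\[
\cE+T\lesssim\frac{|\mu_+-\mu_-|(C_{3r/4}(z))}{\sigma(C_{3r/4}(z))}=o(1).
\]
So Proposition \ref{prop:decay} can be iterated from a small radius $r$ with small excess. It gives $X(z,\theta^kr)\to0$. Lemma \ref{lem:comp} takes care of the intermediate radii.
\end{proof}

\section{A square function estimate}\label{sec:square}

\begin{proposition}\label{prop:square}
The series $\sum_kX(z,r_k)^2$, taken over large $k$, converges at $\sigma$-almost every flat point.
\end{proposition}

\begin{proof}
Fix a small $\eta>0$. By Egorov's theorem it suffices to consider a compact set $F$ of flat points such that, after $u_-$ is multiplied by a constant,
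\begin{equation}\label{eq:F}
X(z,r)\le\eta,\qquad|\ell_{z,r}(z)|\le\eta r,\qquad\fint_{C_r(z)}|g-\tfrac12|\,d\sigma\le\eta
\end{equation}
for all $z\in F$ and all $r$ below a fixed threshold. For $\varepsilon>0$ put
\[
d(y)=\max(\dist(y,F),\varepsilon),\qquad Y_k=\{d\le\eta r_k\},\qquad X_k(y)=X(y,r_k)\mathbf 1_{Y_k}(y).
\]
Below $k\ge k_0$, where $k_0$ is large and independent of $\varepsilon$. Let $\sigma_0$ be the measure of a fixed compact neighborhood of $F$. The sum $S=\sum_k\int X_k^2\,d\sigma$ has finitely many nonzero terms. It is enough to bound it independently of $\varepsilon$.

By the one-third trick, there are finitely many grids of parabolic dyadic cubes, and a constant $K$, such that each $C_r(y)$ lies in one of their cubes $Q\subset C_{Kr}(y)$. For $y\in Y_k$ and $r=r_k$, \eqref{eq:F} and Lemma \ref{lem:comp} give
\begin{gather*}
X(y,r)+r^{-1}|\ell_{y,r}(y)|+\fint_{C_{Kr}(y)}|g-\tfrac12|\,d\sigma\lesssim\eta,\\
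\sigma(C_{2Kr}(y))\approx\sigma(C_r(y))\approx a(y,r)\,r^{n+1}.
\end{gather*}
So Proposition \ref{prop:decay} applies at $(y,r)$ with $\gamma=\fint_Qg\,d\sigma$, if $\eta$ is small. We now fix $\eta$ and let constants depend on it. The doubling property above also gives, for every $w$,
\begin{equation}\label{eq:fub}
\int_{Y_k\cap C_{Kr_k}(w)}\frac{d\sigma(y)}{\sigma(C_{r_k}(y))}\lesssim1 .
\end{equation}

\emph{Step 1: martingale differences.} Let $\Delta_Pg$ be the martingale difference of $g$, with respect to $\sigma$, on a cube $P$ of side $s(P)$. Summing over all the grids, put
\[
\epsilon_k(y)^2=\frac1{\sigma(C_{r_k}(y))}\sum_{P\subset C_{Kr_k}(y)}\Big(\frac{s(P)}{r_k}\Big)^{1/2}\|\Delta_Pg\|_{L^2(\sigma)}^2 .
\]
By \eqref{eq:fub}, orthogonality and $0\le g\le1$,
\begin{equation}\label{eq:eps}
\sum_k\int_{Y_k}\epsilon_k^2\,d\sigma\lesssim\sigma_0 .
\end{equation}
Suppose that $\chi$ is supported in $C_r(y)$ and satisfies
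\begin{equation}\label{eq:haj}
|\chi(w)-\chi(w')|\lesssim\Big(\frac{\|w-w'\|}r\Big)^{1/2}\big(V(w)+V(w')\big),\qquad w,w'\in C_{Kr}(y).
\end{equation}
Then $\|\chi-\fint_P\chi\,d\sigma\|_{L^2(\sigma|_P)}\lesssim(s(P)/r)^{1/2}\|V\|_{L^2(\sigma|_P)}$ for $P\subset Q$. Expand $g-\gamma=\sum_{P\subset Q}\Delta_Pg$ on $Q$ and use Cauchy--Schwarz. This gives
\begin{equation}\label{eq:para}
\frac1{\sigma(C_r(y))}\Big|\int\chi\,d\nu_\gamma\Big|\lesssim\epsilon_k(y)\Big(\fint_{C_{Kr}(y)}V^2\,d\sigma\Big)^{1/2}.
\end{equation}
With $V=1$ we get $\cE\lesssim\epsilon_k(y)$.

\emph{Step 2: the term $T$.} Write $\ell=\ell_{y,r}$ and $\ell_{w,j}=\ell_{w,r_j}$. We claim that $\chi=\varphi_{y,r}\ell/r$ satisfies \eqref{eq:haj} with
\[
V(w)=V_{k,y}(w)=X_k(y)+\sum_{j>k}\Big(\frac{r_j}r\Big)^{1/2}X_j(w)+\min\Big(1,\frac{d(w)}r\Big)^{1/2}.
\]
The function $\chi$ is $C/r$-Lipschitz. So the claim is clear unless
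\[
\max(d(w),d(w'))\le\eta\theta\min(\|w-w'\|,r),
\]
and we assume this. We may also assume that $w\in\supp\varphi_{y,r}$.

For any $v\in Y_m$, apply \eqref{eq:planes} at consecutive scales, down to the last $j$ with $v\in Y_j$. There $r_j\lesssim d(v)$, and so
\begin{equation}\label{eq:height}
|\ell_{v,m}(v)|\lesssim\sum_{j\ge m}r_jX_j(v)+d(v).
\end{equation}
Taking $m=k+1$ and using \eqref{eq:planes} once more, we get $|\ell(v)|\lesssim rV(v)$ for $v\in Y_{k+1}\cap\supp\varphi_{y,r}$. This proves the claim when $\|w-w'\|\ge\theta r/2$.

Otherwise choose $m>k$ with $r_{m+1}\le2\|w-w'\|<r_m$. Then $w,w'\in Y_{m+1}$. By \eqref{eq:planes},
\begin{gather*}
|\nabla\ell-\nabla\ell_{w,m}|\lesssim X_k(y)+\sum_{k<j\le m}X_j(w),\\
|\ell_{w,m}(w')-\ell_{w',m+1}(w')|\lesssim r_m\big(X_m(w)+X_{m+1}(w')\big).
\end{gather*}
Together with \eqref{eq:height}, these give
\[
|\ell(w)-\ell(w')|\lesssim r_mX_k(y)+\sum_{j>k}\min(r_m,r_j)\big(X_j(w)+X_j(w')\big)+d(w)+d(w').
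\]
The right side is $\lesssim(r_mr)^{1/2}(V(w)+V(w'))$. The claim now follows from the product rule and the bound $|\ell(w)|\lesssim rV(w)$.

\emph{Step 3: summation.} By Proposition \ref{prop:decay} and \eqref{eq:para}, for $y\in Y_k$,
\begin{equation}\label{eq:rec}
X_{k+1}(y)^2\le\tfrac14X_k(y)^2+C\epsilon_k(y)^2+C\epsilon_k(y)\Big(\fint_{C_{Kr_k}(y)}V_{k,y}^2\,d\sigma\Big)^{1/2}.
\end{equation}
If $C_{Kr_k}(w)$ meets $Y_k$, then $d(w)\lesssim r_k$, so the sum of $d(w)/r_k$ over such $k$ is bounded. Hence \eqref{eq:fub} gives
\[
\sum_k\int_{Y_k}\fint_{C_{Kr_k}(y)}V_{k,y}^2\,d\sigma\,d\sigma(y)\lesssim S+\sigma_0 .
\]
Integrate \eqref{eq:rec} over $Y_k\supset Y_{k+1}$, sum in $k$, and use \eqref{eq:eps}. We find
\[
S\le\tfrac14S+C\sigma_0+C\sigma_0^{1/2}(S+\sigma_0)^{1/2}.
\]
Thus $S\lesssim\sigma_0$. Letting $\varepsilon\to0$ finishes the proof.
\end{proof}

\section{Construction of the graphs}\label{sec:graph}

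\begin{proposition}\label{prop:graph}
Every Borel set of flat points with positive $\sigma$-measure contains a compact set $F^*$ with $\sigma(F^*)>0$ and the following properties. It lies in a regular graph $\{x_n=A(x',t)\}$, where $A$ is $\frac12$-Lipschitz. For $z\in F^*$ and small $r$ we have $\sigma(C_r(z))\approx r^{n+1}$, with constants depending on $F^*$, and $|\nabla\ell_{z,r}-e_n|\le1/5$.
\end{proposition}

\begin{proof}
Let $\eta$ be small in terms of $\theta$. Write $X_k(z)$, $a_k(z)$, $\ell_{z,k}$ for the quantities at radius $r_k$, and put $\nn_k(z)=\nabla\ell_{z,k}$. Apply Proposition \ref{prop:square} and Egorov's theorem, and rescale around a density point by a power of $\theta$. We obtain a compact subset $F\subset\overline{C_{1/5}}$ of the given set such that $0\in F$, $\nn_0(0)=e_n$, $a_0(0)=1$, $\sigma(C_{1/5}\setminus F)\le\eta$, and
\[
\sum_{k\ge-1}X_k(z)^2\le\eta^2,\qquad|\ell_{z,k}(z)|\le\eta r_k\qquad(z\in F,\ k\ge-1).
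\]
Lemma \ref{lem:comp} shows that, if $z,z'\in F$ and $\|z-z'\|\le r_k/2$, then
\begin{equation}\label{eq:near}
\begin{gathered}
|\nn_k(z')-\nn_k(z)|+|\nn_{k+1}(z')-\nn_k(z)|+r_k^{-1}|\ell_{z,k}(z')|\lesssim\eta,\\
X_k(z')+X_{k+1}(z')\lesssim X_{k-1}(z),\qquad a_k(z')\approx a_k(z).
\end{gathered}
\end{equation}
Let $\pi(x',x_n,t)=(x',t)$, and let $B(p,s)$ denote parabolic balls in $\R^{n-1}\times\R$. Put
\[
F_k=\{z\in F:\ |\nn_j(z)-e_n|\le1/10\ \text{ for }0\le j\le k\},
\]
so that $F_0=F$. We have
\begin{equation}\label{eq:lip}
\|z-z'\|\le\max\big(2\|\pi z-\pi z'\|,\,r_{k+1}\big)\qquad(z\in F_k,\ z'\in F).
\end{equation}
Indeed, if $\|z-z'\|>r_{k+1}$, there is $0\le j\le k$ with $r_{j+1}\le2\|z-z'\|<r_j$. Then \eqref{eq:near} gives $|\nn_j(z)\cdot(z-z')|\lesssim\eta\|z-z'\|$, and \eqref{eq:lip} follows.

\emph{Step 1: the graph.} Let $s_k=r_k/100$. For $z\in F_k$, let $A_{z,k}(x')$ be the affine function whose graph is $\{\ell_{z,k}=0\}$. Its slope is at most $1/9$.

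For $k\ge1$, choose a maximal set $\mathcal N_k\subset F_k$ with $s_k$-separated projections. Take standard bump functions $\phi_{k,z}\ge0$, $z\in\mathcal N_k$, supported in $B(\pi z,3s_k)$. We require $\sum_z\phi_{k,z}\le1$, with equality on the $s_k$-neighborhood $\mathcal U_k$ of $\pi F_k$. Put $\mathcal N_0=\{0\}$, $\phi_{0,0}=1$ and $\mathcal U_0=\R^{n-1}\times\R$. Define
\[
A_0=A_{0,0},\qquad d_{k+1}=\sum_{z\in\mathcal N_{k+1}}\phi_{k+1,z}(A_{z,k+1}-A_k),\qquad A_{k+1}=A_k+d_{k+1}.
\]
Then $A_0$ is constant, $A_k=\sum_z\phi_{k,z}A_{z,k}$ on $\mathcal U_k$, and $\supp d_{k+1}\subset\mathcal U_k$. Therefore
\[
d_{k+1}=\sum_{z,z'}\phi_{k+1,z}\,\phi_{k,z'}\,(A_{z,k+1}-A_{z',k}).
\]

Suppose that $p\in\supp d_m$, and pick $z^*\in F_m$ with $\|\pi z^*-p\|\le3s_m$. For $k<m$, \eqref{eq:lip} shows that the points $z,z'$ contributing at $p$ are within $r_k/2$ of each other and of $z^*$. By \eqref{eq:planes} and \eqref{eq:near}, the functions $b_k$ of Lemma \ref{lem:LP} satisfy $b_{k+1}(p)\lesssim X_{k-1}(z^*)$. Hence $\sum_kb_k^2\lesssim\eta^2$ everywhere.

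On $\mathcal U_k$, both $|\nabla A_k|$ and $|\nabla A_{k+1}|$ are at most $1/9+C\eta$. Off $\mathcal U_k$ the sequence no longer changes. So $A=\lim A_k$ has spatial slope at most $1/9+C\eta$. By Lemma \ref{lem:LP}, $A$ is $\frac12$-Lipschitz, its graph is regular, and $\|\nabla A\|_2\lesssim\eta$. By construction,
\begin{equation}\label{eq:close}
|A-A_{z,k}|\lesssim\eta r_k\quad\text{on }B(\pi z,s_k),\qquad z\in F_k .
\end{equation}
In particular $\bigcap_kF_k$ lies in the graph. It remains to show that a positive part of $\sigma$ survives on this set.

\emph{Step 2: a random walk.} Let $\xi_k$ be independent random vectors in $\R^{n-1}\times\R$. We take $\xi_0$ with a smooth density supported in $B(0,s_0/8)$, and $\xi_k$ distributed as $\delta_{r_k}\xi_0$. Put $P_k=\sum_{j<k}\xi_j$. The density $\rho_k$ of $\sum_{j\ge k}\xi_j$ is a dilate of the smooth function $\rho_0$, and is supported in $B(0,s_k/4)$.

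Let $0\le\psi\le1$ be smooth, equal to $1$ on $[-\frac1{16},\frac1{16}]$ and supported in $[-\frac18,\frac18]$. Put $w_k(y)=\psi((y_n-A(P_k))/r_k)$, so that $w_{k+1}\le w_k$. Define
\[
f_k=\int\rho_k(\pi y-P_k)\,w_k(y)\,d\sigma(y),\qquad v_k=\int\rho_k(p-P_k)\,\nabla A(p)\,dp .
\]
Split $f_k=f_k'+f_k''$ according to $\sigma=\sigma|_F+\sigma|_{F^c}$. The conditional mean of $\rho_{k+1}(p-P_{k+1})$ given $\xi_0,\dots,\xi_{k-1}$ is $\rho_k(p-P_k)$. Therefore $f_k'$ and $f_k''$ are nonnegative supermartingales, with $f_0''\lesssim\eta$. Likewise $v_k$ is a martingale, with $\EE|v_k|^2\lesssim\|\nabla A\|_2^2\lesssim\eta^2$.

Call step $k$ \emph{admissible} if $|f_k-1|<1/2$ and there is $z_k\in F_k$ with $\|\pi z_k-P_k\|<s_k/2$. Let $\tau$ be the first step that is not admissible. By \eqref{eq:meas}, $f_0=1+O(\eta)$, so $\tau\ge1$. We make four observations about steps $k<\tau$.
\begin{itemize}
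\item The test functions in $f_k$ and $f_{k+1}$ are supported in $C_{r_k}(z_k)$. By \eqref{eq:close}, the cutoffs $w_k$ and $w_{k+1}$ equal $1$ on the relevant part of the plane $\{\ell_{z_k,k}=0\}$. So by \eqref{eq:meas}, both $f_k$ and $f_{k+1}$ equal
\[
a_k(z_k)\Big(\frac1{\nn_k(z_k)\cdot e_n}+O(X_k(z_k))\Big).
\]
Hence $a_k(z_k)\approx1$ and $|f_{k+1}-f_k|\lesssim X_k(z_k)$.
\item By \eqref{eq:near} and \eqref{eq:close}, $w_{k+1}=w_k$ at all points $y\in F$ with $\rho_{k+1}(\pi y-P_{k+1})\neq0$ and $w_k(y)\ne0$. So $f'_{k\wedge\tau}$ is a martingale.
\item If $k\le m<\tau$, then $\|z_k-z_m\|\le r_k/2$ by \eqref{eq:lip}, and so $X_k(z_k)\lesssim X_{k-1}(z_m)$. Thus $\sum_{k<\tau}X_k(z_k)^2\lesssim\eta^2$.
\item Integrating by parts and using \eqref{eq:close}, we get $v_k=\nabla A_{z_k,k}+O(\eta)$.
\end{itemize}

Write $f_{k\wedge\tau}=f_0+M_k-I_k$, where $M$ is a martingale and $I$ is predictable and increasing, with $M_0=I_0=0$. The first and third observations give $\EE M_k^2\lesssim\eta^2$. By the second, $I$ is also the compensator of $f''_{k\wedge\tau}$, so $\EE I_\infty\le f_0''\lesssim\eta$. The maximal inequalities now show that, with probability at least $1/2$,
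\begin{equation}\label{eq:event}
|f_k-1|\le\tfrac1{10},\qquad f_k''\le\tfrac1{10},\qquad|v_k|\le\tfrac1{100}\qquad\text{for all }k\le\tau .
\end{equation}

\emph{Step 3: conclusion.} On the event \eqref{eq:event} we have $\tau=\infty$. Suppose instead that $\tau=k+1$. Since $f'_{k+1}>0$, there is $z\in F$ with $\|\pi z-P_{k+1}\|\le s_{k+1}/4$. For $j\le k$ we have $\|z-z_j\|\le r_j/2$ by \eqref{eq:lip}, and $|\nn_j(z_j)-e_n|\le1/50$ by the fourth observation. So $z\in F_{k+1}$ by \eqref{eq:near}. Then step $k+1$ is admissible, a contradiction.

On this event the points $z_k$ converge to some $z\in F$ with $\pi z=\lim P_k$ and $\|z-z_k\|\le r_k/2$. As before, $z\in\bigcap_kF_k$ and $a_k(z)\approx1$ for all $k$. The law of $\lim P_k$ is absolutely continuous. So the set of points of $\bigcap_kF_k$ with $a_k(z)\approx1$ for all $k$ has a projection of positive Lebesgue measure, and hence positive $\cH^{n+1}$ measure. By \eqref{eq:meas}, $\sigma(C_r(z))\approx r^{n+1}$ on this set, so $\sigma$ is comparable to $\cH^{n+1}$ there. Take $F^*$ to be a compact subset of positive measure.
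\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:III}]
The statements about $D$ are in Lemma \ref{lem:hor}. Almost every point of $E\setminus D$ is good, and hence flat, by Proposition \ref{prop:dich} and Corollary \ref{cor:flat}. By Proposition \ref{prop:graph} and exhaustion, $E\setminus D$ is, up to a null set, a countable union of sets $F^*$. On each of them $\sigma$ is comparable to $\cH^{n+1}$, and $\mu_\pm$ are equivalent to $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:I}]
Let $\omega$ be the caloric measure of an open set with pole $p$, and $G$ the Green function. Dynkin's formula says that $(\Delta+\partial_t)G=\omega-\delta_p$ in $\R^{n+1}$. For adjoint caloric measure the operator is $\Delta-\partial_t$. So $(G_+,G_-)$ is a pair off the two poles, with $c_\pm=\mp1$ and $\mu_\pm=\omega^\pm$. Theorem \ref{thm:III} applies.
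\end{proof}

Two caloric measures give a pair in the same way, with $c_+=c_-=-1$ and $D=\varnothing$. We also note why the sets $D$ exhaust $D(\Omega^+,\Omega^-)$. By Hunt's switching identity \cite{Do}, $G_+(z)$ is, as a function of the pole, the occupation density of $Z^*$ started at $z$ and killed at the first positive time it lies outside $\Omega^+$. The same holds for $G_-$ and $Z$. A countable dense set of poles suffices.

\begin{proof}[Proof of Corollary \ref{cor:triple}]
Let $G_1,G_2,G_3$ be the Green functions. For each pair of indices, almost every point of the set is horizontal or flat. At such a point, both sets $\{G_i>0\}$ have lower Lebesgue density at least $1/2$. This cannot hold for three essentially disjoint sets.
\end{proof}

For Theorem \ref{thm:II} we recall a fact from heat potential theory \cite{Do,Wa}. Let $L\subset\overline{C_\rho(y)}$ be compact, and let $O\supset C_{4\rho}(y)$ be open, with Green function $G_O$. The probability that $Z$, started at $p$, hits $L$ before leaving $O$ equals
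\begin{equation}\label{eq:hit}
\int G_O(p,w)\,d\nu_L(w),\qquad\text{where }\supp\nu_L\subset L\text{ and }\nu_L(L)\approx\Cp(L).
\end{equation}
The mass of $\nu_L$ is the capacity of $L$ relative to $O$. It is comparable to $\Cp(L)$ because $G_O$ is comparable to the heat kernel on $C_{2\rho}(y)\times C_{2\rho}(y)$. The same holds for $Z^*$, since capacity and co-capacity coincide.

\begin{proof}[Proof of Theorem \ref{thm:II}]
\emph{Step 1: necessity of \eqref{eq:wiener}.} Let $u_\pm$ be Green functions of $\Omega^\pm$, with any time directions. Let $F^*\subset\Gamma$ be as in Proposition \ref{prop:graph}. We show that almost every $z\in F^*$ lies in $\Gamma(\Omega^+,\Omega^-)$.

For small $r$ put $y=z+re_n$, $\rho=r/100$ and $L=\overline{C_\rho(y)}\setminus\Omega^+$. Let $J$ be the part of $C_{3\rho}(y)$ that the process passes in time before it reaches the times of $C_{2\rho}(y)$. By \eqref{eq:hit}, from any point of $J$ it hits $L$ before leaving $C_{4\rho}(y)$ with probability $\gtrsim\rho^{-n}\Cp(L)$. In that case it leaves $\Omega^+$ inside $C_{4\rho}(y)$.

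On each time slice, $u_+$ is the density of the surviving paths. Also $\fint_Ju_+\gtrsim_zr$, because $z$ is flat, $\nabla\ell_{z,2r}$ is close to $e_n$, and $a_+(z,2r)\gtrsim_z1$. The Markov property therefore gives
\[
r\Cp\big(\overline{C_{r/100}(z+re_n)}\setminus\Omega^+\big)\lesssim_z\mu_+\big(C_{r/25}(z+re_n)\big).
\]
A point of $C_{r/25}(z+re_n)$ has height comparable to $r$ above $\Gamma$, and is within $2r$ of $z$. So by Fubini's theorem,
\[
\int_{F^*}\int_0^1\mu_+\big(C_{r/25}(z+re_n)\big)\,\frac{dr}{r^{n+2}}\,d\cH^{n+1}(z)\lesssim\mu_+(\R^{n+1})<\infty .
\]
The same argument applies to $\Omega^-$. Hence \eqref{eq:wiener} holds for almost every $z\in F^*$.

\emph{Step 2: sufficiency.} Let $F$ be as in (a). By symmetry it is enough to treat the caloric measure of $\Omega^+$. We may assume that $F$ is compact and that the integrals \eqref{eq:wiener} are bounded on $F$, with a single $\kappa$. We take $\kappa$ so small that $C_{10\kappa r}(z+re_n)$ lies above $\Gamma$.

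Let $\omega_0$ and $G_0$ be the caloric measure and Green function of $O_0=\{x_n>A\}$. We take the pole $p$ later than $F$ and very high above $\Gamma$. By the differentiation theorems, there are $N$ and a compact $F'\subset F$ of positive measure such that
\[
\omega_0(C_r(z))\le Nr^{n+1},\qquad\cH^{n+1}(F\cap C_r(z))\ge r^{n+1}/N\qquad(z\in F',\ r\le1/N).
\]
Let $\tilde d$ be the regularized parabolic distance to $\pi F'$. It is Lipschitz and $D_t^{1/2}\tilde d\in\mathrm{BMO}$; see \cite[Section 3]{BEFS}. So $O=\{x_n>A+M\tilde d\}$ lies above a regular graph that contains $F'$. Choose $M$ large in terms of $\kappa$ and $A$. Then a point of $O$ at height $r$ above $\Gamma$ lies in $C_{\kappa r/100}(z+re_n)$ for some $z\in F'$. If $p$ was taken high enough, then $p\in O$.

Let $\rho$ run over the small powers of $1-\kappa/100$, and for each $\rho$ let $z$ run over a maximal $\kappa\rho/100$-separated subset of $F'$. Enumerate the resulting cylinders as $B_i=\overline{C_{\kappa\rho_i/10}(z_i+\rho_ie_n)}$. They cover the part of $O$ near $\Gamma$. We have $B_i\subset\overline{C_{\kappa r}(z+re_n)}$ whenever $z\in F\cap C_{\kappa\rho_i/10}(z_i)$ and $|r-\rho_i|<\kappa\rho_i/10$. These sets of parameters $(z,r)$ have bounded overlap. Integrating \eqref{eq:wiener} over $F$, we get
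\[
\sum_i\rho_i\Cp(B_i\setminus\Omega^+)<\infty .
\]
The standard bound for the Green function by caloric measure \cite[Section 3]{MP} gives
\[
G_0(p,\cdot)\lesssim\rho_i^{-n}\omega_0(C_{C\rho_i}(z_i))\lesssim N\rho_i\quad\text{on }B_i .
\]
By \eqref{eq:hit} and the Borel--Cantelli lemma, almost surely $Z$ hits only finitely many of the sets $B_i\setminus\Omega^+$ before it leaves $O_0$.

By the theorem of Lewis and Murray \cite{LM}, the caloric measure of the domain above a regular graph is equivalent to $\cH^{n+1}$ on the part of the graph earlier than the pole. So with positive probability $Z$ leaves $O$ at a point of $F'$. On this event it stays in $\Omega^+$ during a final interval of time. Its exit point is not in $\Omega^+$, because \eqref{eq:wiener} forces $F'\subset\overline{\Omega^-}$. The Markov property at a rational time now gives a pole in $\Omega^+$ for which $F'$ has positive caloric measure. Steps 1 and 2 prove (a).

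\emph{Step 3: the criteria.} Suppose that the two measures in (b) or (c) are not singular, for some poles. By Theorem \ref{thm:III} and Step 1, either $\cH^n(D)>0$, which can happen only in (b), or some $\Gamma(\Omega^+,\Omega^-)$ has positive $\cH^{n+1}$ measure.

Conversely, if $\cH^n(D(\Omega^+,\Omega^-))>0$, then $\cH^n(D)>0$ for some poles. By Theorem \ref{thm:I}(a), the measures in (b) are then not singular.

Finally, suppose that $\cH^{n+1}(\Gamma(\Omega^+,\Omega^-))>0$. For each phase and either time direction, form the sum $\sum_j2^{-j}\omega^{p_j}$ over a dense sequence of poles. The measure of a set is continuous in the pole. So by (a), $\cH^{n+1}$ restricted to $\Gamma(\Omega^+,\Omega^-)$ is absolutely continuous with respect to each of these sums. The sums for $\Omega^+$ and $\Omega^-$ are therefore not mutually singular, and hence the same is true of some pair of their terms.
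\end{proof}

\end{document}
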